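\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Near-critical loop soups and their scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The clusters of planar loop soups of intensity at most $1/2$ have conformal loop ensembles as scaling limits, and at any larger intensity the limit is trivial. We study the remaining regime, in which the intensity decreases to $1/2$ while the cut-off on small loops is removed.

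We prove that this regime has a nontrivial scaling limit. Fixing one crossing probability, at any value in an interval above the critical one, determines the limit of all connectivities. The limits obtained for different values are dilations of a single object. This object is not scale invariant and differs from the critical soup, whose cluster boundaries form CLE$_4$, but it converges to the critical soup at small scales. The main tool is a spectral gap for the transfer operator of two disjoint clusters.
\end{abstract}

\maketitle

\section{Introduction}

The Brownian loop soup of Lawler and Werner \cite{LW} is a Poisson process of planar loops with conformally invariant intensity $\lambda\mu$. Sheffield and Werner \cite{SW} showed that it has a phase transition at $\lambda=1/2$. For $\lambda\le1/2$ the boundaries of its outermost clusters form a conformal loop ensemble CLE$_\kappa$, with $\kappa=4$ at the critical point. For $\lambda>1/2$ there is only one cluster.

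For $\lambda\le 1/2$, van de Brug, Camia and Lis \cite{BCL} obtained CLE$_\kappa$ as the scaling limit of the random walk loop soup of \cite{LT} with its small loops removed. Lupu \cite{Lup} then showed that the cut-off is not needed. The convergence of the loops themselves has since been sharpened \cite{Qia} and extended to other graphs \cite{Pan}.

These results leave out one regime. Suppose that the cut-off tends to zero while $\lambda$ tends to $1/2$. If $\lambda$ approaches from below, monotonicity shows that the limit is the critical soup. If it approaches from above, the extra loops at the many intermediate scales can join clusters that would otherwise be distinct, and it is not clear that there is a limit at all.

For Bernoulli percolation, the corresponding near-critical limit was proposed by Camia, Fontes and Newman \cite{CFN} and constructed by Garban, Pete and Schramm \cite{GPS1,GPS2}. It is obtained by switching a Poisson set of pivotal points of the critical limit. That construction is not available here, since the loops of CLE$_4$ do not touch. Their four-arm exponent is exactly $2$ \cite{GNQ}, so one expects all scales to contribute comparably to a change of intensity. In the language of physics the perturbation is marginal, as for the four-state Potts model \cite{CNS}.

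In this paper we construct the near-critical limit of the loop soup. We show that it is unique up to dilation, in the sense of Theorem \ref{main}, and that the critical soup is its small-scale limit. We are not aware of earlier convergence results in this regime. Soups with a fixed cut-off and $\lambda>1/2$ have been studied on a cylinder in \cite{JLQ,Eng}, and CLE$_4$ is approached from the non-simple side in \cite{KKMT}.

Several ideas come from earlier work. The comparison of derivatives given by Russo's formula goes back to Kesten \cite{Kes}. Loss of memory under a non-intersection conditioning was used by Lawler \cite{Law} for Brownian paths and in \cite{GPS1} for percolation. A separation lemma for loop soup clusters is proved by Gao, Nolin and Qian \cite{GNQ}. We use their arm estimates, but obtain loss of memory from a compactness argument. The exploration in Section \ref{sec:sprinkling} is inspired by those of \cite{SW,WW}.

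\section{Definitions and main result}\label{sec:def}

Let $\mu$ be the Brownian loop measure, normalized as in \cite{BCL}. Write $B(z,r)$ for an open disc and $B_r=B(0,r)$. Let $\cL(\lambda,\eps)$ be a Poisson process of intensity $\lambda\mu$ on the loops of diameter at least $\eps$. We call $\cL(1/2,0)$ the \emph{critical soup} and denote its law by $\IP_*$.

A \emph{chain} is a finite sequence of loops in which consecutive loops intersect. We write $A\lr_RB$ if some chain of loops of diameter less than $R$ meets both $A$ and $B$. Set
\[
f(\lambda,\eps)=\IP\big(\partial B_1\lr_1\partial B_2\text{ in }\cL(\lambda,\eps)\big),\qquad p_*=f(1/2,0).
\]
For $0<\eps<1$ the function $f$ is continuous, strictly increasing in $\lambda$ and strictly decreasing in $\eps$. We will see that $p_*<1$, whereas $f(\lambda,0)=1$ for $\lambda>1/2$. Hence every value in $(p_*,1)$ is attained along a curve which tends to $(1/2,0)$.

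To record all connections, we consider the space of continua (nonempty compact connected sets) in a domain $D$, with the Hausdorff distance. Its closed subsets form a compact metrizable space in the Fell topology. Let $\cK_D(\lambda,\eps)$ be the closure of the family of continua that are covered by finitely many of the loops of $\cL(\lambda,\eps)$ contained in $D$.

\begin{theorem}\label{main}
There is $p^*\in(p_*,1)$ with the following property. For every $p\in[p_*,p^*)$ and every bounded, simply connected domain $D$, there is a random closed family of continua $\cK_D^p$ such that:
\begin{itemize}
\item[(i)] If $\lambda_n\ge1/2$, $(\lambda_n,\eps_n)\to(1/2,0)$ and $f(\lambda_n,\eps_n)\to p$, then $\cK_D(\lambda_n,\eps_n)$ converges in distribution to $\cK_D^p$.
\item[(ii)] $\cK_D^{p_*}$ is distributed as $\cK_D(1/2,0)$. If $p>p_*$ and $D\supset B_3$, then $\cK_D^p$ has a different law.
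\item[(iii)] For all $p,q\in(p_*,p^*)$ there is $r>0$, independent of $D$, such that $\cK_D^q$ is distributed as $r^{-1}\cK_{rD}^p$.
\item[(iv)] As $r\to0$, $r^{-1}\cK_{rD}^p$ converges in distribution to $\cK_D(1/2,0)$.
\end{itemize}
\end{theorem}

The same limit arises from random walk loop soups with a polynomial cut-off, which is the setting of \cite{BCL}.

\begin{corollary}\label{lattice}
Let $\alpha>0$ be small enough, let $p\in(p_*,p^*)$, and define $\lambda_N$ by $f(\lambda_N,N^{-\alpha})=p$. Take the random walk loop soup of intensity $\lambda_N$ on $N^{-1}\mathbb{Z}^2$, and keep the loops that lie in $D$ and have diameter at least $N^{-\alpha}$. As $N\to\infty$, the family of continua covered by these loops converges in distribution to $\cK_D^p$.
\end{corollary}

Since $D$ is arbitrary, the theorem constructs the limit at all scales, and the restriction $p<p^*$ concerns only the choice of a unit of length. We do not determine the behavior of the limit at very large scales. In particular, we do not prove that its dilations realize every $p<1$. Conformal covariance, and the lattice model without cut-off, are also not treated.

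We end this section with an outline of the proof. We move $(\lambda,\eps)$ along a level curve of $f$ and show that every other connection probability has finite variation along it.

First, we explore the critical soup towards a point and keep track of clusters that are not allowed to meet. This gives a killed Markov chain. In Section \ref{sec:exploration} we prove that its leading eigenvalue is simple and corresponds to the exponent $2$, and that the rest of the spectrum is strictly smaller. Section \ref{sec:prelim} contains the estimates needed for this.

Second, we show in Section \ref{sec:stability} that this structure persists in models close to the critical one. In Section \ref{sec:influence} we deduce that a microscopic change affects all connection probabilities through a single number, up to a summable error. Holding $f$ constant forces that number to be negligible.

Third, we show in Section \ref{sec:sprinkling} that the critical soup percolates after any sprinkling by small discs. This rules out a scale invariant limit other than the critical one. The proof is completed in Section \ref{sec:proof}.

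\section{Preliminary results}\label{sec:prelim}

The letters $c,C$ denote positive constants that may change from line to line. We use the following known results.
\begin{itemize}
\item[(A)] \cite[Lemma 4.5]{BCL} For the critical soup in a bounded domain, almost surely, for every $\delta'>0$ there is $\delta>0$ such that every chain of loops of diameter less than $\delta$ has diameter less than $\delta'$.
\item[(B)] \cite{SW} Each cluster of the critical soup in a disc is at positive distance from the boundary, and the outer boundaries of the outermost clusters form CLE$_4$. For $\lambda>1/2$ the soup in a disc is a single cluster.
\item[(C)] \cite[Theorem 1.1 and Proposition 3.2]{GNQ} For CLE$_4$ in $B_1$, the probability that two loops each meet $\partial B_d$ and $\partial B_{1/2}$ is of order $d^2$. For CLE$_4$ in the upper half-plane, the probability that some loop meets $\partial B_d$ and $\partial B_{1/2}$ is of order $d$.
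\end{itemize}
Applying (B) in overlapping small discs gives $f(\lambda,0)=1$ for $\lambda>1/2$.

By the Mecke formula \cite{LP}, an event of positive probability is turned into one of positive probability if we delete finitely many loops and add finitely many loops from sets of positive $\mu$-mass. We call this a \emph{finite modification}. We will add \emph{tubes}, that is, loops which stay very close to a given arc and make small circuits around its endpoints.

By (A), deleting finitely many loops makes all chains in a bounded region as small as we wish. Thus an annulus is crossed with probability less than one, and $p_*<1$. By the BK inequality \cite{vdB}, the number of crossings of an annulus by chains with no loop in common has an exponential tail.

We need a slightly larger class of configurations than the soups $\cL(\lambda,\eps)$.

\begin{definition}
A \emph{model} is a soup $\cL(\lambda,\eps)$ with $\lambda\ge1/2$ and $\eps>0$, possibly together with independent, identically distributed \emph{decorations} at the sites of a lattice $\ell\mathbb{Z}^2$. A decoration is a finite family of loops and closed discs within distance $100\ell$ of its site. Its members take part in chains as loops do. The \emph{microscopic scale} is $\sigma=\max(\eps,100\ell)$, or $\sigma=\eps$ if there are no decorations.
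\end{definition}

A \emph{path} in a family of sets is a concatenation of finitely many curves, each contained in a member of the family. The next lemma bounds the expected number of places where such paths come close to a fixed set without being joined to it.

\begin{lemma}\label{miss}
There is $\beta\in(0,1/3)$ such that the following holds for $100d\le\delta$. Let $A$ be a continuum of diameter at least $\delta$, let $B$ be a set at distance at least $\delta$ from $A$, and let $W$ be a fixed family of sets. Let $\Lambda$ be the set of loops of diameter less than $\delta$ that meet $A$ at two points more than $2d$ apart. Take a Poisson process on $\Lambda$ of intensity at least $\mu/2$.

Let $W_z$ be the union of the paths in $W$ that start in $B$ and avoid $B(z,d)$. For every $100d$-separated set $Z$ of points within distance $d$ of $A$,
\[
\sum_{z\in Z}\IP\big(W_z\text{ meets }\overline{B(z,d)}\text{ and meets no loop of the process}\big)\le C(d/\delta)^\beta.
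\]
\end{lemma}

\begin{proof}
We order the points $z\in Z$ for which $W_z$ meets $\overline{B(z,d)}$. Having chosen $z_1,\dots,z_{i-1}$, follow a path from $B$ to the closed disc of an unchosen point, and let $z_i$ be the first unchosen point whose disc it meets. Then $W_{z_i}$ meets the discs of $z_1,\dots,z_{i-1}$.

For $w\in Z$ and $d\le s\le\delta/100$, consider the loops in $B(w,30s)\setminus B(w,2s)$ that contain a circuit around $w$ between the radii $2s$ and $3s$, and another between $10s$ and $20s$. They belong to $\Lambda$, they have mass $c>0$, and they meet every path from $B$ to $\overline{B(w,d)}$.

Take these families for $w=z_1,\dots,z_{i-1}$ with $s=d$, and for $w=z_i$ with $s=100d,100^2d,\dots$. They are disjoint. So the term of $z_i$ is at most $Ce^{-ci}(d/\delta)^\beta$, and we sum over $i$.
\end{proof}

\begin{lemma}\label{continuity}
Consider a model with $\eps\le d$, or the critical soup. Let $\delta\le R\le\infty$, and let $A,B$ be continua of diameter at least $\delta$.
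\begin{itemize}
\item[(i)] If $\dist(A,B)\ge\delta$, the probability that $B\lr_R\{x:\dist(x,A)\le d\}$ holds and $B\lr_RA$ fails is at most $C(d/\delta)^\beta$.
\item[(ii)] If $\dist(A,B)\le d$, then $\IP(A\lr_RB)\ge1-C(d/\delta)^\beta$.
\item[(iii)] For $\cL(1/2,\eps)$ we have $\IP(A\lr_1B)\to\IP_*(A\lr_1B)$ as $\eps\to0$, uniformly over continua of diameter at least $\delta$ in a given disc.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), cover the neighborhood of $A$ by discs of radius $d$ whose centers form boundedly many separated sets. Apply Lemma \ref{miss}, with $W$ the available loops outside $\Lambda$. For (ii), use the circuits from its proof. For (iii), convergence for a fixed pair holds because chains are finite. By (i) and (ii), it is enough to check a finite net of pairs.
\end{proof}

\begin{definition}
A model is \emph{$(M,\delta)$-good} if $\lambda\le1/2+\delta$ and
\begin{equation}\label{good}
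\IP(A\lr_RB)\le\IP_*(A\lr_RB)+\delta
\end{equation}
for every $R\in[M\sigma,1]$ and all continua $A,B$ of diameter at least $R/10$ in a common disc of radius $MR$.
\end{definition}

\begin{lemma}\label{decay}
There is an absolute constant $C$ such that, for $M$ large and $\delta$ small, every $(M,\delta)$-good model satisfies
\[
\IP\big(B(z,R)\lr_R\partial B(z,tR)\big)\le Ce^{-t/C},\qquad R\in[M\sigma,1],\ t\ge1.
\]
The critical soup satisfies the same bound for all $R$.
\end{lemma}

\begin{proof}
By (A) and scaling, $\IP_*(\partial B_{mR}\lr_R\partial B_{2mR})\to0$ as $m\to\infty$. Fix a large $m$ and use \eqref{good}. The translates of this event on a grid of mesh $mR$ have small probability and bounded range of dependence. The Peierls argument gives the claim.
\end{proof}

We record a consequence for later use.
\begin{itemize}
\item[(D)] Suppose that this bound holds at scale $R$. Add objects which meet each disc of radius $R$ with probability at most $q$. Then the probabilities in \eqref{good} increase by an amount that tends to $0$ with $q$, uniformly.
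\end{itemize}
Indeed, the original chains that meet $A$ stay within distance $tR$ of it with high probability.

\section{Exploration towards a point}\label{sec:exploration}

We first define the exploration at radius $\rho$ around the origin. The loops contained in $B_\rho$ are hidden. We follow every other loop from a point outside $B_\rho$, and hide the successive arcs which run from a visit to $\partial B_{\rho/2}$ until the next visit to $\partial B_\rho$. These arcs are called \emph{strands}. Everything else is revealed, including the endpoints of the strands.

Given what is revealed, the hidden loops form a soup in $B_\rho$, and the strands are independent Brownian paths conditioned on their exit points. This is the usual decomposition of $\mu$ according to crossings of an annulus; see \cite{Wer}. Two loops are adjacent if their revealed parts intersect. The components for this relation are called \emph{classes}.

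A \emph{state} consists of the following data:
\begin{itemize}
\item finitely many pairs of strand endpoints, on $\partial B_{1/2}$ and $\partial B_1$;
\item countably many compact, path connected pieces in $\overline{B_1}\setminus B_{1/2}$;
\item a partition of the strands and pieces into classes;
\item a nonempty set of pairs of distinct classes, said to be \emph{in conflict}.
\end{itemize}
We allow all such data, whether or not they come from a soup. Encoded as sequences, they form a space with a countably generated $\sigma$-field.

Starting from a state $\tau$, sample its strands and an independent critical soup in $B_1$, and explore at radius $e^{-n}$. Old classes may merge. Two new classes are in conflict if they contain old classes in conflict. We say that the exploration \emph{survives} if no two classes in conflict have merged, and some two classes in conflict both meet $\overline{B_{e^{-n}}}$. In that case the data in this disc, rescaled, form a new state.

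This defines a killed Markov chain with kernel $P$. We use the supremum norm for functions, total variation for measures, and the corresponding operator norm.

Let $b=e^{-k}$, where $k$ is a large absolute constant fixed in Lemma \ref{strands}. For $n>k$, let $L_n$ be the event that $\overline{B_{e^{-n}}}$ is met by a strand of $\tau$ or by a loop not contained in $B_b$. Let $\cN$ be the set of states from which, for some $n>k$, the chain has positive probability of surviving $n$ steps without $L_n$. The main result of this section is the following.

\begin{theorem}\label{spectral}
There are a bounded function $h\ge0$ and a finite measure $\pi$ with $\pi(h)=1$ such that
\[
\|e^{2n}P^n-h\otimes\pi\|\to0.
\]
Moreover, $h>0$ on $\cN$.
\end{theorem}

We first control the strands of an arbitrary state. An \emph{excursion} of a strand is one of the successive arcs which run from a visit to $\partial B_b$ until the next visit to $\partial B_{1/4}$. Let $\mathcal{W}$ be the law of Brownian motion started uniformly on $\partial B_b$ and stopped on $\partial B_{1/4}$.

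Let $\mathcal{O}$ be the event that a strand contains a circuit around the origin in $B_{1/4}\setminus B_b$. On $\mathcal{O}$ the chain dies within $k+1$ steps, since both classes in conflict would have to cross the circuit.

\begin{lemma}\label{strands}
For $k$ large and every state, the law of the excursions on $\mathcal{O}^c$ is dominated by $\sum_{j\ge0}2^{-j}\mathcal{W}^{\otimes j}$. When there is at least one excursion, the law of their unordered collection is also dominated by that of the excursions of a single loop, under $\mu$ restricted to loops in $B_1$ that meet $\partial B_b$ and $\partial B_{1/4}$.
\end{lemma}

\begin{proof}
Run the strands one after another, and condition on the past and on the occurrence of a further excursion. A strand is an $h$-transform of Brownian motion. By Harnack's inequality, on its way to $\partial B_b$ it has conditional probability at least $c$ of making a circuit in each of $k-4$ successive annuli. The excursion that follows has conditional law at most $C\mathcal{W}$. Thus $j$ excursions, together with $\mathcal{O}^c$, have law at most $(Ce^{-ck})^j\mathcal{W}^{\otimes j}$.

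Brownian motion from $\partial B_{1/4}$ reaches $\partial B_b$ before $\partial B_1$ with density at least $c/k$ relative to the uniform law. Hence $\mu$ gives at least $j^{-1}(c/k)^j\mathcal{W}^{\otimes j}$ to loops with $j$ excursions. Now take $k$ large.
\end{proof}

For the critical soup in $B_1$ and $1\le m<n$, let $Q_{m,n}$ be the number of classes at radius $e^{-n}$ that meet both $\overline{B_{e^{-n}}}$ and the complement of $B_{e^{-m}}$.

\begin{lemma}\label{compact}
Some power of $P$ is compact, and the spectral radius $\varrho$ of $P$ is at least $e^{-2}$. Furthermore,
\begin{equation}\label{pairs}
\IE\big[Q_{m,n}(Q_{m,n}-1)\big]\le Cm^2\|P^{n-m-1}\|.
\end{equation}
\end{lemma}

\begin{proof}
Form classes at radius $b/e$ using only the soup and the excursions. Everything else lies outside $B_b$. It can therefore affect the new state only through the classes that cross from $\overline{B_{b/e}}$ to $\partial B_b$, of which there are finitely many by (A). So the new state is a function of the soup, the excursions, and a partition and conflict relation on a finite set.

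Discard the event that this set is large, and apply Lemma \ref{strands}. We find that $P^{k+1}$ is a norm limit of kernels having a bounded density with respect to a finite measure $\nu_0$. Such a kernel maps probability measures into a bounded subset of $L^2(\nu_0)$, and is Hilbert--Schmidt on that space. Its square is compact, and hence so is $P^{2k+2}$.

For \eqref{pairs}, note that $\IE Q_{m,m+1}^2\le Cm^2$. Indeed, the loops of diameter at least $e^{-m}$ that meet $B_{e^{-m}}$ have mass at most $Cm$, and the BK inequality controls crossings by smaller loops. Each pair counted in \eqref{pairs} contains a pair counted at radius $e^{-m-1}$ which survives when it alone is declared to be in conflict. This gives \eqref{pairs}. Taking $m=1$ and using (C), we get $\varrho\ge e^{-2}$.
\end{proof}

Compactness implies that $\|P^n\|\le Cn^C\varrho^n$. We next show that long loops and third classes are negligible on this scale.

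\begin{lemma}\label{long}
For every state, the probability of surviving $n$ steps with $L_n$ is at most $Ce^{-(2+\beta)n}$.
\end{lemma}

\begin{proof}
Put $d=e^{-n}$, which we may assume to be small. Let $E_z$ be the event that there exist
\begin{itemize}
\item a maximal arc $\gamma$ in $B(z,b)$ of a curve that leaves $B(z,b)$, such that $\gamma$ meets $\overline{B(z,d)}$, and
\item a component $\Gamma$, for paths in $\overline{B(z,b)}\setminus B(z,d)$, that crosses this annulus,
\end{itemize}
such that no loop contained in $B(z,b)$ meets both $\Gamma$ and $\gamma\setminus B(z,d)$. Survival with $L_n$ implies $E_0$, since one of the two classes in conflict does not contain the long curve.

By Lemma \ref{strands}, we may replace the strands by at most one extra loop. For $|z|\le1$, the soup in $B_2$ has probability at least $c$ of containing no loop that meets $B(z,b)$ and leaves $B(z,1)$. Our probability is thus at most $C\,\mathbb{Q}(E_z)$ for every such $z$. Here $\mathbb{Q}$ is the finite measure describing the soup in $B_2$ with at most one extra loop, taken from $\mu$ restricted to loops in $B_2$ of diameter at least $1/8$. It remains to show that
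\begin{equation}\label{sumE}
\sum_z\mathbb{Q}(E_z)\le Cd^\beta,
\end{equation}
where $z$ runs over a grid of mesh $100d$ in $B_1$.

Put $\delta=b/100$, and cut each loop of diameter at least $b/2$ into arcs $A$ of diameter between $\delta$ and $3\delta$. Choose $x_A\in A$. Call a \emph{source} any component, for paths in the shell $10\delta\le|x-x_A|\le20\delta$, that crosses the shell. A source contains an arc of a loop of diameter $\delta/2$, or a chain of smaller loops crossing the middle of the shell. So the numbers of arcs and of sources have finite second moments.

On $E_z$, some $A\subset\gamma$ meets $\overline{B(z,d)}$. A path in $\Gamma$ leads from some source $B$ to this disc inside $\overline{B(x_A,20\delta)}$. No loop of the set $\Lambda$ associated with $A$ meets $\Gamma$, because such a loop meets $A$ outside $B(z,d)$. The sources do not depend on the loops in $\Lambda$.

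Use the Mecke formula for the loop containing $A$, and condition on all loops outside $\Lambda$. Lemma \ref{miss}, with these loops restricted to $\overline{B(x_A,20\delta)}$ as $W$, bounds the contribution of each pair $(A,B)$ by $Cd^\beta$. This proves \eqref{sumE}.
\end{proof}

\begin{lemma}\label{three}
As $m\to\infty$, $\IP(Q_{m,m+m^4}\ge3)=o(\varrho^{m+m^4})$.
\end{lemma}

\begin{proof}
Given two of the classes, the other loops form a Poisson process of loops not adjacent to them. In particular they avoid a fixed path that crosses the annulus.

We work in the inner half of the annulus, on a logarithmic scale. By the Beurling estimate, the loops that avoid the path and cross a given subannulus of ratio $e^j$ have mass at most $Ce^{-cj}$. Together with (A), this shows that each subannulus of ratio $e$ has probability at least $c$ of not being crossed by a chain.

Except with probability $Cm^4e^{-cm^2}$, no loop crosses a subannulus of ratio $e^{m^2}$. Without such loops there are $cm^2$ subannuli whose crossings are independent. A third crossing therefore has conditional probability at most $Ce^{-cm^2}$. We conclude by \eqref{pairs}.
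\end{proof}

Explore a critical soup $\omega$ in $B_1$ at radius $e^{-m-m^4}$. Call $\omega$ \emph{clean} if the following two conditions hold.
\begin{itemize}
\item Exactly two classes $X,Y$ are counted by $Q_{m,m+m^4}$.
\item There are disjoint arcs from $\partial B_1$ to $X$ and to $Y$ which avoid $\overline{B_{e^{-m}}}$, the first avoiding $\overline Y$ and the second avoiding $\overline X$.
\end{itemize}
Let $\Psi(\omega)$ be the resulting state, with $X,Y$ as the only pair in conflict. Let $\nu$ be its law on the event that $\omega$ is clean.

\begin{lemma}\label{splice}
For $m$ large and $n=k+m+m^4$ the following hold.
\begin{itemize}
\item[(i)] $P^n=G+H$, where $G,H\ge0$, $G(\tau,\cdot)\ll\nu$ for all $\tau$, and $\|H\|\le\varrho^n/2$.
\item[(ii)] If $\tau\in\cN$, then $\nu\ll P^j(\tau,\cdot)$ for all large $j$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), let $\omega$ consist of the loops in $B_b$, rescaled. Let $H$ be the part of $P^n$ on which $L_{k+m}$ occurs or $Q_{m,m+m^4}(\omega)\ge3$. By Lemmas \ref{long} and \ref{three},
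\[
\|H\|\le Ce^{-(2+\beta)m}\|P^{m^4}\|+o(\varrho^n)=o(\varrho^n).
\]
On the rest of the survival event, the outer curves can reach only two of the classes of $\omega$ that meet the final disc. These two must be the classes in conflict, so the final state is $\Psi(\omega)$.

The outer curves attached to $X$ and $Y$ provide the arcs in the definition of a clean soup. These curves are independent of $\omega$. If one of them met the closure of the other class, it would almost surely make small circuits around the first point of contact, and so meet that class. Thus $\omega$ is clean, which proves (i).

For (ii), choose $l$ such that survival for $l$ steps without $L_l$ has positive probability. Let $\omega_1$ be a sample in this event, and let $\omega_2$ be an independent clean soup, rescaled to $B_s$. Here $s=e^{-i}$ for any $i>l$. Replace the loops of $\omega_1$ in $B_s$ by $\omega_2$. It suffices to find a finite modification after which the final state is $\Psi(\omega_2)$.

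In $\omega_1$, two finite chains lead from classes of $\tau$ in conflict to $\overline{B_{e^{-l}}}$. Stop each at the first loop meeting this disc. That loop lies in $B_b$. We keep
\begin{itemize}
\item the loops not contained in $B_b$;
\item the two chains without their last loops;
\item the loops of $\omega_2$ that are hidden or belong to classes meeting its final disc.
\end{itemize}
We delete all other loops of diameter at least $\delta$.

The two last loops contain disjoint arcs from the shortened chains to $\partial B_{e^{-l}}$. Continue these arcs disjointly to $\partial B_s$, and then along the arcs of $\omega_2$ to $X$ and $Y$. Add a thin tube along each of the two resulting arcs.

Each arc is at positive distance from the other, from the kept outer curves that it does not meet, and from the kept part of $\omega_2$ other than its target. The outer curves it does meet were already in its class in $\omega_1$. By (A), the chains formed by the remaining loops are arbitrarily small when $\delta$ is small. Those that touch a kept outer curve were already present in $\omega_1$. By (B), $X$ and $Y$ are at positive distance from $\partial B_s$, so the remaining loops that cross this circle do not reach them. Hence $X$ and $Y$ become attached to classes in conflict, no conflict is violated, and nothing else changes in the final disc.
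\end{proof}

\begin{proof}[Proof of Theorem \ref{spectral}]
By the Krein--Rutman theorem there are nonzero $h\ge0$ and $\pi\ge0$ with $Ph=\varrho h$ and $\pi P=\varrho\pi$.

Let $g\ne0$ be any eigenfunction with eigenvalue $\zeta$ of modulus $\varrho$. It does not vanish $\nu$-almost everywhere, since otherwise $\zeta^ng=Hg$. In particular $\nu(h)>0$, and Lemma \ref{splice}(ii) gives $h>0$ on $\cN$. Outside $\cN$ we have $P^j1\le Ce^{-(2+\beta)j}$ by Lemma \ref{long}. Hence $\pi(\cN)>0$, $\pi(h)>0$ and $\nu\ll\pi$.

We have $P^j|g|\ge\varrho^j|g|$, and integration against $\pi$ gives equality $\pi$-almost everywhere. Choose $\tau\in\cN$ at which equality holds for all $j$. For large $j$, the function $g$ then has the same argument as $\zeta^jg(\tau)$, $\nu$-almost everywhere on $\{g\ne0\}$. So $\zeta=\varrho$ and $\nu(g)\ne0$. The eigenspace is therefore one-dimensional. There is no Jordan block, since $Pg=\varrho g+h$ would give $\pi(h)=0$. After normalization, compactness yields
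\[
\|\varrho^{-j}P^j-h\otimes\pi\|\to0.
\]

It remains to show that $\varrho\le e^{-2}$. Let $\varphi(\tau)$ be the probability that no classes in conflict merge when everything hidden is revealed. A soup made of two disjoint radial tubes and very small chains shows that $\nu(\varphi)>0$. So $\pi(\varphi)>0$.

Explore the soup in $B_1$ at radius $1/10$. By a finite modification, the following has positive probability. Two classes meet $\partial B_{2/3}$ and stay within $1/100$ of $[0,3/4]$ and $[-3/4,0]$ respectively. All other classes have diameter less than $1/100$. The state in which these two are in conflict lies in $\cN$.

Applying $P^j$ to $\varphi$, we see that with probability at least $c\varrho^j$ these classes lie in different clusters which both meet $B_{e^{-j}}$. The conditions outside $B_{1/10}$ make both clusters outermost. By (C), $\varrho\le e^{-2}$.
\end{proof}

\section{Stability of the exploration}\label{sec:stability}

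The exploration is also a Markov chain in any model, at radii $\rho\ge10\sigma$. A decoration is hidden if its site is at distance less than $\rho-\sigma$ from the center, and is revealed otherwise. When there are decorations we always take a lattice site as the center, so the kernels do not depend on the center.

Fix $K=e^n$ and put $\rho_j=K^{-j}/100$. Let $T_j$ be the kernel of the model from radius $\rho_j$ to radius $\rho_{j+1}$.

We also need an initial measure. Take a uniform center $z\in B(3/2,1/10)$, and explore the loops of diameter less than $1$ at radius $\rho_0$ around $z$. Let the classes meeting $\partial B_1$ be in conflict with those meeting $\partial B_2$, and kill the chain if a class meets both. Let $\pi_{-1}$ be the law of this state, on the event that no loop meeting $B_3$ has a revealed part of diameter at least $1/2$.

\begin{proposition}\label{stable}
There is $C_1\ge2$ such that, for all large $K$, there are $M,\delta,c_1>0$ with the following property. Consider an $(M,\delta)$-good model with $\sigma\le c_1\rho_0$, and let $N$ be the largest index with $\sigma\le c_1\rho_N$. There are functions $h_0,\dots,h_N\ge0$ with
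\[
\|h_0\|=1,\qquad \pi_{-1}(h_0)\ge1/C_1,\qquad 1/C_1\le\|h_{j+1}\|/\|h_j\|\le C_1.
\]
For every $m\le N$ and every function $\varphi$ with $\|\varphi\|\le1$, there is a number $a_m(\varphi)$ such that $\|a_m(\varphi)h_m\|\le C_1$ and
\begin{equation}\label{rankone}
\big\|K^{2(m-j)}T_j\cdots T_{m-1}\varphi-a_m(\varphi)h_j\big\|\le C_1(4C_1)^{j-m},\qquad 0\le j\le m.
\end{equation}
\end{proposition}

The kernels $T_j$ and $P^n$ are not close, because states contain the smallest loops. We compare kernels which differ only away from the two ends.

Let $\sM$, $\sC$ and $\sN$ stand for the model, the critical soup and $\cL(1/2,\eps)$. We couple them so that $\sN$ is contained in the other two. A word in these letters specifies which of the three supplies the loops that cease to be hidden at each step, and so defines a kernel. Call a word \emph{admissible} if $\sM$ and $\sC$ are never adjacent. Put $k_1=k+3$.

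\begin{lemma}\label{words}
Given $n$ and $\theta>0$, there are $M,\delta,c_1$ such that the following holds in every $(M,\delta)$-good model, for starting radii $\rho\in[\sigma/c_1,\rho_0]$. Two admissible words of length $n$ that agree in their first $k_1$ and last $k_1$ letters give kernels at distance at most $\theta$.

The same holds for the final laws if the exploration starts as in the definition of $\pi_{-1}$, with an extra first letter for the outer loops. In this case only the last $k_1$ letters need to agree.
\end{lemma}

\begin{proof}
It suffices to compare a word with the one obtained by changing its middle letters to $\sN$. We discard several events, each of arbitrarily small probability.

Call an object small if its diameter is less than $R$. By Lemma \ref{decay}, we can choose $R/\rho$, depending only on $n$ and $\theta$, so that all chains of small objects of $\sM$ or of $\sC$ meeting $B_\rho$ have diameter less than $\rho e^{-n}/100$. By admissibility, every chain of small objects in the mixed configuration is then a chain of $\sM$ or a chain of $\sC$. If $\delta$ is small, we may also assume that all other loops in $B_\rho$ belong to $\sN$.

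Cut these loops, and the excursions of the strands, into arcs of diameter between $R/10$ and $R$. The arcs are independent of the small objects. On $\mathcal{O}$ both explorations die. On its complement the number of arcs is tight, uniformly in the state, by Lemma \ref{strands}. By \eqref{good}, Lemma \ref{continuity}(iii) and a union bound, we may assume that any two arcs joined by a small chain of $\sM$ or $\sC$ are also joined by a small chain of $\sN$.

A small chain containing an object removed by the change of letters lies well inside $B_{b\rho}$ and well outside the final disc. It can matter only by joining two of the arcs. These arcs are also joined by a nearby chain of $\sN$, which is present and revealed for both words. The final states are therefore equal.

For the second statement, Lemma \ref{decay} lets us restrict attention to a large disc. We include arcs of $\partial B_1$ and $\partial B_2$ in the list. There are no other initial pieces, so the argument applies everywhere away from the final disc.
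\end{proof}

\begin{proof}[Proof of Proposition \ref{stable}]
Let $A_j$ be the kernel of $\sM^{k_1}\sN$ starting at $\rho_j$, and $A_j'$ that of $\sN\sM^{k_1}$ ending at $\rho_{j+1}$. Set
\[
g_j=e^{4k_1+4}A_jh,\qquad \pi_j=\pi A_j'.
\]
By Lemma \ref{words}, $T_j$ is as close as we wish to $A_jP^{n-2k_1-2}A_j'$. Given $\theta>0$, choose first $K$ by Theorem \ref{spectral}, and then $M,\delta,c_1$, so that
\begin{equation}\label{decomp}
S_j:=K^2T_j=g_j\otimes\pi_j+E_j,\qquad\|E_j\|\le\theta.
\end{equation}
We claim that, for a constant $C_0$ independent of $\theta$ and $K$, we can also arrange that
\begin{equation}\label{overlap}
\|g_j\|\le C_0,\qquad\|\pi_{j-1}\|\le C_0,\qquad\pi_{j-1}(g_j)\ge1/C_0,\qquad 0\le j\le N.
\end{equation}
The upper bounds are clear. For $j\ge1$, compare $\sC^{k_1}\sN\sM^{2k_1}\sN\sC^{k_1}$ with $\sC^{4k_1+2}$. Applying $\pi$ on the left and $h$ on the right shows that $\pi_{j-1}(g_j)$ is close to $1$.

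For $j=0$, the second part of Lemma \ref{words} reduces the claim to positivity of the mean of $h$ in the critical soup. Place two chains of short tubes on the horizontal line through $z$, running from near $z$ to distance $7/10$ on either side. Make all other chains in $B(z,10)$ small. This gives a state in $\cN$ with positive probability, by an event whose definition is the same for all $z\in B(3/2,1/10)$. So \eqref{overlap} holds.

Put $h_N=g_N$ and $h_j=S_jh_{j+1}$. We show by downward induction that
\begin{equation}\label{cone}
\pi_{j-1}(h_j)\ge\|h_j\|/(4C_0^2).
\end{equation}
Let $x=\pi_j(h_{j+1})$. By \eqref{decomp} and the induction hypothesis, $\|h_j-xg_j\|\le4C_0^2\theta x$. For small $\theta$ this gives $\pi_{j-1}(h_j)\ge x/(2C_0)$ and $\|h_j\|\le2C_0x$. This proves \eqref{cone}, and shows that consecutive norms are comparable. We divide all $h_j$ by $\|h_0\|$.

Given $\varphi_m=\varphi$, define for $i=m,\dots,1$
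\[
b_i=\frac{\pi_{i-1}(\varphi_i)}{\pi_{i-1}(h_i)},\qquad
\varphi_{i-1}=S_{i-1}(\varphi_i-b_ih_i)=E_{i-1}(\varphi_i-b_ih_i).
\]
By \eqref{cone}, $\|b_ih_i\|\le C\|\varphi_i\|$ and $\|\varphi_i\|\le(C\theta)^{m-i}$, where $C$ depends only on $C_0$. With $a_m(\varphi)=\sum_{i=1}^mb_i$ we have
\[
S_j\cdots S_{m-1}\varphi-a_m(\varphi)h_j=\varphi_j-\sum_{i=1}^jb_ih_j.
\]
The $i$th term of the sum has norm at most $C^{j-i+1}(C\theta)^{m-i}$. Choose $C_1$ in terms of $C_0$, and then $\theta$ small, to obtain the stated bounds.
\end{proof}

\section{Comparison of influences}\label{sec:influence}

Fix $K$ so large that Proposition \ref{stable} applies and $K^\beta\ge4C_1$. Define $a>0$ by $K^a=2C_1$. From now on, \emph{good} refers to the corresponding $M$ and $\delta$. We take $\delta$ small enough that also
\begin{equation}\label{deltasmall}
\IP_*(\partial B_{1/8}\lr_1\partial B_{1/4})<1-2\delta.
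\end{equation}

An \emph{observable} $F$ is given by a number $R\le1$, finitely many nondegenerate continua called \emph{terminals}, and a list of pairs of disjoint terminals. It is the event that $A\lr_RB$ fails for every listed pair. Its dilation $rF$ is obtained by multiplying the terminals and $R$ by $r$. Let $F_0$ be the complement of $\{\partial B_1\lr_1\partial B_2\}$, and write $f=1-\IP(F_0)$ in any model.

We consider two kinds of Lipschitz paths of good models.
\begin{itemize}
\item[(a)] There are no decorations, and $\lambda$ and $\log\eps$ vary. We put $\mathcal{E}=|d\lambda|+\eps^a|d\log\eps|$.
\item[(b)] Only the law $\chi$ of the decorations varies. We put $\mathcal{E}=\sigma^a\|d\chi\|$.
\end{itemize}

\begin{proposition}\label{compare}
For every observable $F$ there is $C_F$ such that, along any such path and for $C_F\sigma\le r\le1$,
\[
|d\IP(rF)|\le C_F\,r^{-a}\big(|df|+\mathcal{E}\big).
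\]
The constant depends only on the number of terminals, an upper bound on the diameter of their union, and lower bounds on $R$, on their diameters and on the distances within listed pairs.
\end{proposition}

Explore the objects of diameter less than $R$ around $z$, at a radius $\rho$ much smaller than these lower bounds. Label each class with the terminals it meets. Two classes are in conflict if their labels include the two members of a listed pair, one in each class.

Call the exploration \emph{active} if no class meets both members of a listed pair, and some labelled class meets $\overline{B(z,\rho)}$. If it is not active, no change inside the disc affects $F$. Call an active exploration \emph{irregular} in either of the following cases.
\begin{itemize}
\item[(I)] For some listed pair $(A,B)$, in either order, both $A$ and a class labelled $B$ meet $\overline{B(z,\rho)}$.
\item[(II)] Some loop with a strand has a point at distance at least $R-\rho$ from $z$.
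\end{itemize}

If (II) fails, the restriction to diameters less than $R$ puts no constraint on the strands. If (I) fails, meeting a terminal inside the disc cannot complete a listed pair. So when both fail, the exploration continues as the chain of Section \ref{sec:stability}, and $F$ fails exactly when two classes in conflict merge.

\begin{lemma}\label{irregular}
In a good model with $R\ge M\sigma$, and for $\rho\ge10\sigma$,
\[
\int\IP(\text{active})\,dz\le C_F,\qquad\int\IP(\text{irregular})\,dz\le C_F\rho^{2+\beta}.
\]
The same bounds hold with $\ell^2\sum_{z\in\ell\mathbb{Z}^2}$ in place of the integral.
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{decay}.

For (I), take $\Lambda$ as in Lemma \ref{miss} with $d=\rho$, and let $W$ be the other objects. Every loop in $\Lambda$ meets $A$ at a revealed point. Since the exploration is active, no such loop belongs to a class labelled $B$. Thus $W_z$ reaches the disc and meets no loop in $\Lambda$. Divide the centers into $100\rho$-separated families and apply Lemma \ref{miss}.

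For (II), let $x$ be the distant point. The loop has diameter in $[R-2\rho,R)$ and lies in $B(x,R)$. So outside $B(z,10\rho)$ it avoids one of eight fixed sectors of angle $\pi/2$ with vertex $z$. The Brownian exponent of the complementary cone is $2/3$, and the loop must travel through this cone twice. By scaling, the diameter and the shape of a loop are independent under $\mu$ modulo translations. These loops therefore have mass at most $C_F\,\rho\cdot\rho^{4/3}$.

When $z$ is far from the terminals, activity also requires a long chain of other loops. The Mecke formula and Lemma \ref{decay} then make the bound integrable in $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
By the uniformity in $F$, we may assume that $r=K^{-i}$. Choose $j_0=j_0(F)$ so that the discussion above applies to $rF$ at the radii $\rho_j$ with $j\ge i+j_0$. For $F_0$ we take $j_0=0$.

Let $J$ be the first such $j$ at which the exploration around $z$ is not irregular, and let $\tau_J$ be its state. Functions are taken to be zero when the chain is dead. Define
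\[
\Pi(rF)=\int\IE\big[K^{2J}h_J(\tau_J);\,J\le N\big]\,dz.
\]
By Lemma \ref{irregular} and scaling, the probability of being irregular at $j$, and that of being active with $J=j$, both have integral at most
\begin{equation}\label{Jbound}
C_FK^{-2j}(4C_1)^{i-j}.
\end{equation}
It follows that
\begin{equation}\label{Pi}
0\le\Pi(rF)\le C_F\|h_i\|\le C_Fr^{-a},\qquad \Pi(F_0)\ge c\,\pi_{-1}(h_0)\ge c.
\end{equation}

Consider case (a). Let $\gamma$ be a loop through the origin, and let $m\le N$ be maximal with $\diam\gamma<\rho_m$. Let $\varphi_\gamma(\tau)$ be the probability, from a state $\tau$ at radius $\rho_m$, that classes in conflict merge when $\gamma$ is added but do not merge without it. Put $a(\gamma)=a_m(\varphi_\gamma)$. This number does not depend on the observable. If $\diam\gamma\ge\rho_0$, put $m=0$ and $a(\gamma)=0$.

Let $I(z+\gamma)$ be the probability that $rF$ holds, but fails after $z+\gamma$ is added. We claim that
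\begin{equation}\label{factor}
\int I(z+\gamma)\,dz=K^{-2m}\Big(a(\gamma)\Pi(rF)+O_F\big(K^{-a(m-i)}\big)\Big).
\end{equation}
Suppose that $m\ge i+j_0$. On $\{J=j\}$ with $j\le m$, the conditional probability is $T_j\cdots T_{m-1}\varphi_\gamma(\tau_j)$, and we use \eqref{rankone}. The contribution of $\{J>m\}$ to the left side is bounded by \eqref{Jbound}. For its contribution to the right side we use $\|a(\gamma)h_j\|\le C_1^{j-m+1}$. The total error, divided by $K^{-2m}$, is at most
\[
C_F\sum_{j=i}^m(4C_1)^{i-j}(4C_1)^{j-m}+C_F\sum_{j>m}(4C_1)^{i-j}C_1^{j-m}\le C_F(2C_1)^{i-m}.
\]
If $m<i+j_0$, the left side of \eqref{factor} is at most $C_FK^{-2i}$ by Lemma \ref{decay}, and $|a(\gamma)|\Pi(rF)\le C_FC_1^{i-m}$. Both fit in the error term. This proves \eqref{factor}.

Russo's formula for Poisson processes \cite{LP} expresses $-d\IP(rF)$ as the integral of $I$ against the change of intensity. It applies in the whole plane by Lemma \ref{decay}. Per unit area, loops of diameter $s$ have mass $cs^{-3}ds$, and $K^{-m}$ is comparable to $s$. Integrating \eqref{factor} over $\eps\le s<1$ gives
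\begin{equation}\label{russo}
-d\IP(rF)=\Pi(rF)\,d\mathcal{A}+O_F(r^{-a}\mathcal{E}),
\end{equation}
where $d\mathcal{A}$ is the same for all observables.

In case (b), let $\varphi$ describe the effect of replacing the empty decoration at the center by a given one. Take $m=N$, and replace integrals over $z$ by lattice sums. Since $K^{-N}$ is comparable to $\sigma$, we again obtain \eqref{russo}, with an error multiplied by $(\sigma/\ell)^2$. We use, and from now on mean by case (b), only models with $\eps\le100\ell$, for which this factor is constant.

For $F_0$, \eqref{russo} and \eqref{Pi} give $|d\mathcal{A}|\le C(|df|+\mathcal{E})$. Substituting this in \eqref{russo} completes the proof.
\end{proof}

\section{Sprinkling the critical soup}\label{sec:sprinkling}

In this section we use that the boundary exponent in (C) is exactly $1$.

\begin{proposition}\label{sprinkle}
Fix $t>0$. Add to the critical soup a closed disc of radius $100\ell$ at each site of $\ell\mathbb{Z}^2$, independently with probability $t$. Then $\IP(\partial B_{1/8}\lr_1\partial B_{1/4})\to1$ as $\ell\to0$.
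\end{proposition}

\begin{proof}
We test sites one at a time, and define simply connected domains $\Omega_n\ni0$, starting from $\Omega_0=B_{1/4}$. If the tested site carries a disc, we remove the closure of the union of this disc and the clusters of the soup in $\Omega_n$ that meet it. We then keep the component of the origin. Otherwise we declare the closed square of side $\ell$ centered at the site to be \emph{dead}. Given the past, the loops in $\Omega_n$ form a critical soup.

Let $u_n(x)$ be the probability that Brownian motion from $x$ meets a dead square before leaving $\Omega_n$, and put $U_n=u_n(0)$. We stop when $\dist(0,\partial\Omega_n)\le\ell^{1/2}$, when the origin is removed, or when $U_n\ge1/2$.

Let $\Omega'$ be the component of the origin in $\{x\in\Omega_n:\dist(x,\partial\Omega_n)>10\ell\}$. We always test a site nearest to some point $z\in\partial\Omega'$. Thus every disc found is joined to $\partial B_{1/4}$ by a chain, and every dead square meets the complement of $\Omega'$.

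It follows that the component of the origin in $\Omega'$ minus the dead squares is simply connected. The function $u_n$ is harmonic there, and equals $1$ on dead squares. By the maximum principle, its level set through the origin contains a continuum $\Gamma$ which reaches a point $z\in\partial\Omega'$ outside the dead squares. We use this point $z$. Its site has not been tested before, so there are at most $C\ell^{-2}$ steps. It suffices to show that $U_n$ is unlikely to reach $1/2$.

Map $\Omega_n$ conformally onto the unit disc, fixing the origin. Let $w$ be the image of $z$, and put $\eta=1-|w|$. By the Beurling estimate, $w$ and the images of the dead squares are within $C\ell^{1/4}$ of the unit circle. By Koebe's theorem, a failed test increases $U_n$ by at most $C\eta$, and the image of a disc found at the site contains $B(w,c\eta)$.

Suppose that $U_n\ge1/4$ and that the site carries a disc. Let $s\in[\ell^{1/5},\ell^{1/10}]$ be dyadic. Consider the disc of radius $s$ centered on $[0,w]$ whose boundary passes through $w$. By (C), with probability at least $c\eta/s$ a cluster in this disc joins $B(w,c\eta)$ to the complement of $B(w,s)$. Call this event $V_s$.

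On $V_s$, the removed set contains a path of diameter at least $s/2$, within $2s$ of $w$ and at distance at least $cs$ from the unit circle. Brownian motion from the origin hits this path before the dead squares with probability at least $cs$. On the path we have $u_n\ge c$, because Brownian motion from there hits the image of $\Gamma$ with probability at least $c$. Hence $U_n-U_{n+1}\ge cs$ on $V_s$.

Put $v=\ell^{-1/10}$. A sum of distinct dyadic numbers is at most twice the largest one. So, given the past and the presence of the disc,
\[
\IE\min(U_n-U_{n+1},1/v)\ge c\sum_ss\,\IP(V_s)\ge c\eta\log(1/\ell).
\]
For $U_n\ge1/4$ and $\ell$ small we conclude that, given the past,
\[
\IE\,e^{v(U_{n+1}-U_n)}\le1+Cv\eta-ctv\eta\log(1/\ell)\le1.
\]
If $U_n<1/4$, then $U_{n+1}\le1/3$. Thus $e^{vU_n}-ne^{v/3}$ is a supermartingale until we stop. The probability that $U_n$ reaches $1/2$ is at most $C\ell^{-2}e^{-v/6}$, which tends to $0$.
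\end{proof}

\section{Proof of main result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
There are five steps. We show that the relevant soups are good, prove convergence of the observables, and deduce convergence of the continua. We then identify the small-scale behavior and draw the conclusions.

\medskip
{\bf Step 1.} We claim that there is $p^*>p_*$ such that \eqref{good} holds with $\delta/2$ in place of $\delta$, whenever $\lambda\ge1/2$ is close to $1/2$ and $f(\lambda,\eps)\le p^*$. By scaling and monotonicity in $\eps$, it suffices to consider $R=1$.

By Lemma \ref{continuity}(ii), there is $d_0>0$ such that $\IP_*(A\lr_1B)\ge1-\delta/4$ for the pairs in \eqref{good} at distance less than $d_0$. These pairs need no further attention. For all other pairs, Proposition \ref{compare} holds with a common constant $C$.

Fix a small $\eps_0$. By (D), if $\lambda$ is close to $1/2$, then \eqref{good} holds with $\delta/4$ for all cut-offs at least $\eps_0$. Now decrease the cut-off from $\eps_0$ to $\eps$. As long as the model is good, each of the probabilities changes in total by at most
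\[
C\big(p^*-f(1/2,\eps_0)+\eps_0^a\big).
\]
This is less than $\delta/4$ if $\eps_0$ and $p^*-p_*$ are small. By (D), the model then cannot cease to be good along the way. This proves the claim.

\medskip
{\bf Step 2.} Let $p\in(p_*,p^*)$, and define $\eps(\lambda)$ by $f(\lambda,\eps(\lambda))=p$. This function is continuous and monotone, and tends to $0$ as $\lambda\downarrow1/2$. Along its graph we have $df=0$. For every observable $F$, Proposition \ref{compare} bounds the variation of $\IP(F)$ between $\lambda$ and $1/2$ by
\[
C_F\big(\lambda-1/2+\eps(\lambda)^a\big).
\]
Hence $\IP(F)$ converges along the curve.

Take a sequence as in (i). Moving the cut-off from $\eps_n$ to $\eps(\lambda_n)$ changes $\IP(F)$ by at most $C_F|f(\lambda_n,\eps_n)-p|+o(1)$. So the sequence gives the same limit.

If $p=p_*$, move the cut-off from $\eps_n$ to a fixed $\eps_0$ instead. Letting $n\to\infty$ and then $\eps_0\to0$ shows that the limit is $\IP_*(F)$.

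\medskip
{\bf Step 3.} Fix $d>0$. By Lemma \ref{decay}, we can choose $R$ so that, with probability at least $1-d$, all chains of loops of diameter less than $R$ that meet $D$ have diameter less than $d$. This holds uniformly for large $n$.

The law of the loops in $D$ of diameter at least $R$ converges in total variation. Condition on these loops, and cut them into finitely many nondegenerate arcs of diameter at most $d$. Form a graph on the arcs by joining $A$ and $B$ if they intersect or if $A\lr_RB$. The absence of a given set of edges between disjoint arcs is an observable. By Step 2, the conditional law of the graph converges.

Every continuum of $\cK_D(\lambda_n,\eps_n)$ of diameter more than $d$ is within Hausdorff distance $3d$ of the union of the arcs in a connected subgraph. Conversely, each such union at distance more than $d$ from $\partial D$ is within $d$ of a member of $\cK_D(\lambda_n,\eps_n)$. Smaller continua are within $d$ of points, and the loops become dense as $n\to\infty$.

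So the graph determines $\cK_D(\lambda_n,\eps_n)$ up to an error that vanishes with $d$, in probability and uniformly for large $n$. This proves (i). The choice $\lambda_n=1/2$ gives the first statement of (ii).

\medskip
{\bf Step 4.} Fix $p\in(p_*,p^*)$. For $r\le1$ let
\[
g(r)=\lim_{\lambda\downarrow1/2}f\big(\lambda,\eps(\lambda)/r\big).
\]
This is the limit of $1-\IP(rF_0)$ along the curve of Step 2. The function $g$ is nondecreasing, $g\ge p_*$ and $g(1)=p$. It is continuous, by Lemma \ref{continuity}(i) and because a short interval of diameters has small mass locally. We claim that
\begin{equation}\label{UV}
g(r)\to p_*\qquad\text{as }r\to0.
\end{equation}

We choose, in this order, $H$ large, $t_0$ small, $\ell$ small and $\lambda$ close to $1/2$. Put $\eps=\eps(\lambda)$ and $\sigma=100\ell$. Write $\cL(\lambda,\eps)$ as the union of $\cL(1/2,\eps)$ and an independent family of extra loops. Delete the extra loops of diameter at least $\ell$. This changes the probability of each observable by $o(1)$ as $\lambda\downarrow1/2$. Assign each remaining extra loop to the site of $\ell\mathbb{Z}^2$ nearest to its leftmost point.

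For $s,t\in[0,1]$ define a model as follows. Each site keeps its whole family of extra loops with probability $s$. Independently, it receives a disc of radius $100\ell$ with probability $t$. Starting from $(s,t)=(1,0)$, decrease $s$ and increase $t$ so that $f$ stays constant. Stop when $s=0$ or $t=t_0$.

We check that these models are good. For $M\sigma\le R\le H\sigma$, this follows from Step 1 and (D), since $t_0$ is small. For $R\ge H\sigma$, the pairs at distance less than $d_0R$ are treated as in Step 1. For the other pairs, Proposition \ref{compare} bounds the total change by $C(\sigma/R)^a\le CH^{-a}$, as long as the model is good. For large $H$, goodness therefore persists along the path.

Suppose that the path ends at $t=t_0$ for a sequence $\lambda\downarrow1/2$. Then $\eps\to0$, and \eqref{good} and \eqref{deltasmall} show that the critical soup sprinkled with parameter $t_0$ satisfies
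\[
\IP(\partial B_{1/8}\lr_1\partial B_{1/4})\le1-\delta.
\]
For small $\ell$ this contradicts Proposition \ref{sprinkle}. So the path ends at $s=0$ when $\lambda$ is close to $1/2$.

Take $r=H\sigma$. At the end of the path, the model is contained in the critical soup with sprinkling $t_0$. Hence $1-\IP(rF_0)\le p_*+CH^2t_0$ there. Along the path this quantity changes by at most $CH^{-a}$. We obtain
\[
g(H\sigma)\le p_*+CH^2t_0+CH^{-a},
\]
which proves \eqref{UV}.

\medskip
{\bf Step 5.} By scale invariance of $\mu$, the families $r^{-1}\cK_{rD}(\lambda,\eps)$ and $\cK_D(\lambda,\eps/r)$ have the same law. So (i) shows that $r^{-1}\cK^p_{rD}$ is distributed as $\cK_D^{g(r)}$. By \eqref{UV} and continuity, $g$ takes every value $q\in(p_*,p]$. This proves (iii), exchanging $p$ and $q$ if necessary.

For (iv), let $r_n\to0$. Choose $\lambda_n\downarrow1/2$ so fast that $\cK_D(\lambda_n,\eps(\lambda_n)/r_n)$ approximates $r_n^{-1}\cK^p_{r_nD}$ in law, the cut-off tends to $0$, and the crossing probability tends to $p_*$. Then apply (i).

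Finally, let $p>p_*$ and $D\supset B_3$. Consider the closed event that the family contains a continuum in $\overline{B_2}\setminus B_1$ which meets both circles. With probability at least $c>0$, no loop in $D$ of diameter at least $1$ meets this annulus, independently of the smaller loops. Couple $\cL(\lambda_n,\eps_n)\supset\cL(1/2,\eps_n)$. The probabilities of the event in the two soups then differ by at least $c(p-p_*)+o(1)$.

For the smaller soup, the probability converges to that for $\cK_D(1/2,0)$, since by the proof of Lemma \ref{continuity}(i) taking the closure almost surely creates no new crossing. Hence the event is strictly more likely for $\cK_D^p$. This completes the proof of (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{lattice}]
We use \cite[Corollary 5.4]{LT} and \cite[Propositions 6.1 and 6.2]{BCL}. (The proof of Proposition 6.2 is omitted in \cite{BCL}, as being similar to that of Proposition 6.1. Theorem \ref{main} does not depend on it.) For some $\theta<2$, they give a coupling of the two soups of intensity $1$ in a large disc with the following property, with probability tending to $1$. The loops of duration at least $N^{\theta-2}$ are matched within uniform distance $CN^{-1}\log N$, and two of them intersect if and only if their partners do. We thin the matched pairs to intensity $\lambda_N$.

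Take $\alpha<\min(1-\theta/2,1/3)$. By Gaussian tail bounds, with high probability all loops of diameter at least $N^{-\alpha}/2$ are matched. The expected number of Brownian loops with diameter within $CN^{-1}\log N$ of the cut-off tends to $0$. So the loops kept in the two soups correspond, and so do the chains of small loops in Step 3.

It remains to compare the graphs of Step 3. Let $A,B$ be disjoint arcs. Suppose that a small Brownian chain comes within $2CN^{-1}\log N$ of both. Apply Lemma \ref{miss} at $A$ and then at $B$, with a small fixed $d$. Except with probability $O(d^\beta)$, some small chain then contains loops of diameter at least $d$ which meet $A$ and $B$. There are finitely many loops of this size near the arcs, and almost surely their intersections with the arcs persist under small perturbations \cite[Lemma 5.5]{BCL}. So $A$ and $B$ are joined in both graphs. If no such chain exists, they are joined in neither.

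Intersecting arcs are likewise joined in both graphs by a small circuit of fixed size, with high probability. The two graphs therefore agree with probability tending to $1$, and Step 3 gives the result.
\end{proof}

\end{document}
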